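\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\PC}{P||C_{\max}}
\newcommand{\Fold}{\mathrm{Fold}}
\newcommand{\Verify}{\mathrm{Verify}}
\newcommand{\Sq}{\mathrm{Square}}

\begin{document}

\title{\bf On the optimal running time of approximation schemes\\ for identical machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the running time of a polynomial time approximation scheme (PTAS) for makespan minimization on identical machines, $\PC$, has to depend on the accuracy $\eps$. With $n$ denoting the number of jobs, our results are as follows.
\begin{itemize}
\item There is a deterministic PTAS that runs in $2^{O(1/\eps)}+O(n)$ time. The best previous bound was $2^{O((1/\eps)\log(1/\eps))}+O(n)$.
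\item A PTAS that runs in $2^{f(1/\eps)}n^{O(1)}$ time decides 3SAT instances of size $N$ in $2^{f(O(N\log^*N))+O(\sqrt N)}$ time. The reduction behind the $2^{(1/\eps)^{1-\delta}}$ lower bound of Chen, Jansen and Zhang has $N^{1+\delta}$ in place of $N\log^*N$.
\item A PTAS that runs in $2^{o((1/\eps)/\log^*(1/\eps))}n^{O(1)}$ time also yields a subexponential algorithm for Subset Sum.
\end{itemize}
Hence the exponent $O(1/\eps)$ is optimal up to a factor $\log^*(1/\eps)$, unless both 3SAT and Subset Sum have subexponential algorithms.

\bigskip
\noindent{\bf Keywords:} Makespan minimization; Approximation schemes; Lower bounds; Discrepancy
\end{abstract}

\section{Introduction}

NP-hardness does not tell us how fast the running time of an approximation scheme must grow as the accuracy improves. For that one needs a reduction that controls the accuracy in terms of the size of a hard instance, usually of 3SAT. We measure a 3SAT instance by the total number $N$ of its variables and clauses. By the Sparsification Lemma, the hypothesis of Impagliazzo, Paturi and Zane~\cite{IPZ} takes the following form.

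\medskip
\noindent{\bf Exponential Time Hypothesis (ETH):} For some $\delta>0$, no algorithm decides 3SAT in $O(2^{\delta N})$ time.
\medskip

In 2026 OpenAI announced a refutation of ETH; see~\cite{DL,MIT} for discussion. A weaker assumption is the Satisfiability Hypothesis (SH), which excludes only $2^{O(N^{1-\delta})}$ time for every $\delta>0$ (we follow the formulation in~\cite{Jansen26}). In view of this development we state our lower bounds as transfers of running times. None of our theorems assumes ETH, its negation, or SH.

In the problem $\PC$ we are given $m$ identical machines and $n$ jobs with processing times $p_j>0$. Each job must be assigned to one machine. The load of a machine is the sum of the processing times of its jobs, and the makespan, which is to be minimized, is the largest load. We write $\OPT$ for the optimum.

Hochbaum and Shmoys~\cite{HS} gave the first PTAS, and Alon et al.~\cite{AAWY} gave one whose degree in $n$ does not depend on $\eps$. Later schemes run in $2^{O(f(1/\eps))}+n^{O(1)}$ time. Jansen~\cite{Jansen10} achieved $f(k)=k^2\log^3k$. This was lowered to $k\log^4k$ by Jansen, Klein and Verschae~\cite{JKV}, to $k\log^2k$ by Jansen and Rohwedder~\cite{JR}, and to $k\log k\log\log k$ by Berndt et al.~\cite{BDJR}. Very recently Jansen~\cite{Jansen26} reached $k\log k$, even for uniformly related machines.

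On the side of lower bounds, Chen, Jansen and Zhang~\cite{CJZ} reduced 3SAT to scheduling with integer processing times and makespan $O(2^{3/\delta}N^{1+\delta})$. They concluded that under ETH no PTAS runs in $2^{O((1/\eps)^{1-\delta})}+n^{O(1)}$ time. Jansen~\cite{Jansen26} shows that SH suffices for this conclusion, and points out that it excludes neither the exponent $O(1/\eps)$ nor $O((1/\eps)/\log(1/\eps))$. Indeed, even for the best choice of $\delta$ the above bound on the makespan is $N2^{\Theta(\sqrt{\log N})}$. For a fixed number of machines, which is also treated in~\cite{CJZ}, a tight reduction was found by Bringmann, D\"urr and W\k{e}grzycki~\cite{BDW}.

We improve both sides. Logarithms are binary, and $\log^*x$ is the least $j\ge1$ for which the $j$-fold logarithm of $x$ is at most $1$.

\begin{theorem}\label{th:ptas}
There is a deterministic PTAS for $\PC$ with running time $2^{O(1/\eps)}+O(n)$.
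\end{theorem}

\begin{theorem}\label{th:sat}
Let $f$ be nonnegative and nondecreasing. If $\PC$ has a PTAS with running time $2^{f(1/\eps)}n^{O(1)}$, then 3SAT can be decided in $2^{f(O(N\log^*N))+O(\sqrt N)}$ time.
\end{theorem}

\begin{theorem}\label{th:subset}
If $\PC$ has a PTAS with running time $2^{o((1/\eps)/\log^*(1/\eps))}n^{O(1)}$, then for every $\delta>0$, Subset Sum with $N$ integers of $N$ bits can be decided in $O(2^{\delta N})$ time.
\end{theorem}

As in~\cite{Jansen26}, Theorem~\ref{th:ptas} counts arithmetic operations, including rounding. The bit complexity is $2^{O(1/\eps)}$ plus a polynomial in the input length.

Theorem~\ref{th:sat} contains the lower bound of~\cite{CJZ} for approximation schemes, under ETH or SH. It also transfers much smaller savings. For example, the exponent $(1/\eps)/\log^a(1/\eps)$ would give the exponent $O(N\log^*N/\log^aN)$ for 3SAT, whereas the earlier reduction gives no saving at all in this range. The comparison is summarized in Table~\ref{tab}.

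\begin{table}[ht]
\centering
\caption{Previous and new bounds for $\PC$}\label{tab}
\smallskip
\begin{tabular}{|l|c|c|}
\hline
 & Previous & This paper\\ \hline
Running time of a PTAS & $2^{O((1/\eps)\log(1/\eps))}+O(n)$ \cite{Jansen26} & $2^{O(1/\eps)}+O(n)$\\ \hline
Makespan needed to encode 3SAT & $O(2^{3/\delta}N^{1+\delta})$ \cite{CJZ} & $O(N\log^*N)$\\ \hline
\end{tabular}
\end{table}

A gap remains. We have not been able to remove the factor $\log^*N$, and we do not know whether a $2^{o(1/\eps)}n^{O(1)}$ time PTAS exists. Moreover, our hard instances have many jobs, so they do not improve the bounds of~\cite{CJZ} for exact algorithms in terms of $n$.

Theorem~\ref{th:ptas} rests on a dynamic program that counts the jobs of $O(1/\eps)$ coarse size classes exactly, and keeps only a short summary of the sizes inside each class. Theorems~\ref{th:sat} and~\ref{th:subset} rest on a reduction that stores the given instance in the \emph{multiplicities} of the jobs. The processing times merely describe a small device that reads these multiplicities.

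\section{A Single Exponential Approximation Scheme}\label{sec:alg}

We may assume $n\ge\max\{m,2\}$ and $\eps\le1$. Let $k=\lceil16/\eps\rceil$, and scale the processing times so that $\max\{\max_jp_j,\sum_jp_j/m\}=k^2/2$. List scheduling shows that $k^2/2\le\OPT\le k^2$.

A job is \emph{small} if its processing time is less than $k$. Any other job, of processing time $p$, has \emph{class} $c=\lfloor p/k\rfloor$ and \emph{offset} $i=\lfloor(p-ck)/c\rfloor$. The pair $(c,i)$ is its \emph{type}, and
\[
1\le c\le k,\qquad 0\le i<g_c:=\lceil k/c\rceil .
\]
We round $p$ down to the \emph{size} $c(k+i)$, which loses less than $c$. All sizes of class $c$ lie in $[ck,(c+1)k)$.

A multiset $J$ of rounded jobs is identified with its vector of multiplicities $J(c,i)$. Its \emph{profile} is the vector of the numbers $n_c(J)=\sum_iJ(c,i)$. Let $b$ be the multiset of all rounded jobs. A \emph{$T$-configuration} is a possibly empty multiset of total size at most $T$. If $T\le k^2$, every $T$-configuration $C$ satisfies
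\begin{equation}\label{eq:profile}
\sum_c c\,n_c(C)\le k .
\end{equation}

\begin{theorem}\label{th:test}
Given $b$, $m$ and an integer $0\le T\le k^2$, in $2^{O(k)}\log^{O(1)}n$ time we can either conclude that $b$ is not a sum of $m$ $T$-configurations, or write $b$ as a sum of $m$ $(T+7k)$-configurations that satisfy \eqref{eq:profile}. The configurations are listed with multiplicities.
\end{theorem}

Let us first derive Theorem~\ref{th:ptas}. We try all values of $T$ and take the least one for which the algorithm succeeds. Since jobs were rounded down to integers, $T\le\OPT$. By \eqref{eq:profile}, restoring the processing times adds at most $k$ to each load. We then visit the machines in turn, and add small jobs to the current machine while its load is below $k^2/2$. Every small job is placed, because the total processing time is at most $mk^2/2$. The makespan is at most $\OPT+8k\le(1+\eps)\OPT$. The running time is $2^{O(k)}\log^{O(1)}n+O(n)$, which is $2^{O(k)}+O(n)$ by the inequality $xy\le x^2+y^2$.

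\subsection{Overview of the Algorithm}

We start from the halving method of Jansen and Rohwedder~\cite{JR}. A schedule can be split into two halves that contain nearly the same jobs. After $t$ rounds of splitting every piece contains approximately $b/2^t$, and a dynamic program can assemble the pieces from the bottom up. There are $\sum_cg_c=\Theta(k\log k)$ types, so we cannot afford to record the multiplicity of each type in a piece.

The slot relaxation of Buchem et al.~\cite{BRVW} shows that less is needed. If the profile of every machine is integral, then the jobs inside a class may be assigned fractionally. Whether the jobs of $b$ can fractionally replace those of another multiset $J$ is governed by the convex functions
\[
\psi_{c,\theta}(J)=\sum_{i<\theta}(\theta-i)\,J(c,i),\qquad\theta\in\mathbb Z .
\]
By convexity it suffices to control these functions at a sparse set of checkpoints. Now fix a depth $t$ of the recursion. If $b$ has very many jobs below a checkpoint compared with $2^t$, the error at that checkpoint is harmless, and we forget it. If $b$ has at most $2^t$ such jobs, they are so rare in a piece that we can list them. Only about $\sqrt{g_c}$ checkpoints of class $c$ lie in between, and $\sum_c\sqrt{g_c}=O(k)$.

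\subsection{Weights and Checkpoints}

A job of class $c$ has \emph{weight} $\omega_c=\min\{c,\lfloor\sqrt{k/c}\rfloor\}\ge1$. Note that $\sum_c\omega_c\le2k$.

\begin{lemma}\label{le:count}
There are at most $2^{W+O(k)}$ multisets of total weight at most $W$.
\end{lemma}
\begin{proof}
Write $\omega(J)$ for the total weight of $J$. Since $(1-x)^{-1}\le4^x$ for $0\le x\le1/2$, the number in question is at most
\[
2^W\sum_J2^{-\omega(J)}=2^W\prod_c(1-2^{-\omega_c})^{-g_c}\le2^W\,4^{\sum_cg_c2^{-\omega_c}} .
\]
We have $g_c2^{-\omega_c}\le k2^{-c}+g_c2^{-\lfloor\sqrt{k/c}\rfloor}\le k2^{-c}+O(1)$, so the last sum is $O(k)$.
\end{proof}

By \eqref{eq:profile} a $T$-configuration has weight at most $k$. Similarly a $(T+5k)$-configuration has weight at most $k+5$. Both families therefore have $2^{O(k)}$ members. They are closed under removing jobs, so they can be listed in $2^{O(k)}$ time.

Let $F_c(\theta)=\sum_{i<\theta}b(c,i)$. This function is nondecreasing, and $\psi_{c,\theta}(b)-\psi_{c,\theta-1}(b)=F_c(\theta)$. Let $h_c=\lceil\sqrt{g_c}\rceil$. The \emph{level} of $\theta$ in class $c$ is $\lfloor\log_{1+1/h_c}F_c(\theta)\rfloor$, or $-\infty$ if $F_c(\theta)=0$. An integer $\theta\in[0,g_c]$ is a \emph{checkpoint} of class $c$ if it is a multiple of $h_c$, or equals $g_c$, or has a smaller level than $\theta+1$.

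We call a multiset $J$ \emph{good} if it has the same profile as $b$ and
\[
\psi_{c,\theta}(J)\le\psi_{c,\theta}(b)+F_c(\theta)\qquad\text{for every class $c$ and every checkpoint $\theta$ of $c$.}
\]

\begin{lemma}\label{le:check}
\emph{(a)} For any $x>0$, class $c$ has $O(\sqrt{g_c}\log(2g_c))$ checkpoints with $x<F_c(\theta)\le16g_c^3x$.

\emph{(b)} If $J$ is good, then $\psi_{c,\theta}(J)\le\psi_{c,\theta+3}(b)$ for every $c$ and every integer $\theta\le g_c$.
\end{lemma}
\begin{proof}
(a) There are $O(\sqrt{g_c})$ checkpoints of the first two kinds. Those of the third kind have distinct levels, and the given range meets $O(h_c\log(2g_c))$ levels.

(b) For $\theta\le0$ the left side is $0$. Otherwise choose consecutive checkpoints $\alpha<\beta$ with $\alpha\le\theta\le\beta$, and put $\nu=F_c(\alpha+1)$. Then $\beta-\alpha\le h_c$, and $\alpha+1,\dots,\beta$ have the same level. Hence $F_c(\alpha)\le F_c(\beta)\le(1+1/h_c)\nu\le2\nu$. Since $\psi_{c,\theta}(J)$ is convex in $\theta$, we may interpolate between its bounds at $\alpha$ and $\beta$. This gives
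\[
\psi_{c,\theta}(J)\le\psi_{c,\alpha}(b)+(\theta-\alpha)(1+1/h_c)\nu+2\nu
\le\psi_{c,\alpha}(b)+(\theta-\alpha+3)\nu\le\psi_{c,\theta+3}(b).\qedhere
\]
\end{proof}

\subsection{Dynamic Programming}

If $n_c(b)>g_cm$ for some $c$, we reject, which is correct by \eqref{eq:profile}. Otherwise let $L=\lceil\log m\rceil$. For an integer $t\ge0$ we say that
\begin{itemize}
\item a type $(c,i)$ is \emph{rare at depth $t$} if $F_c(i+1)\le2^t$;
\item a checkpoint $\theta$ of class $c$ is \emph{open at depth $t$} if $F_c(\theta)\le16g_c^32^t$.
\end{itemize}
Both properties persist as $t$ grows, and every checkpoint is open at depth $L$. In each class, at most $2^t$ jobs of $b$ are rare at depth $t$. So the total weight of these jobs over all classes is at most $2k\cdot2^t$.

A \emph{piece} $X$ is a multiset of $T$-configurations, stored as a vector of multiplicities. Let $|X|$ be their number and $J=J(X)$ their sum. The \emph{$t$-signature} of $X$ consists of $|X|$, the profile of $J$, the multiplicities in $J$ of the types that are rare at depth $t$, and the values $\psi_{c,\theta}(J)$ at the checkpoints that are open at depth $t$. Signatures are additive under unions of pieces, and the $(t+1)$-signature determines the $t$-signature.

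The piece $X$ is \emph{$t$-admissible} if the following conditions hold. They depend only on its $t$-signature.
\begin{itemize}
\item[(A1)] $\lfloor m/2^t\rfloor\le|X|\le\lceil m/2^t\rceil$.
\item[(A2)] $|n_c(J)-n_c(b)/2^t|\le8g_c^2$ for every class $c$.
\item[(A3)] The jobs of $J$ that are rare at depth $t$ have total weight at most $20k$.
\item[(A4)] $|\psi_{c,\theta}(J)-\psi_{c,\theta}(b)/2^t|\le8g_c^3$ for every checkpoint that is open at depth $t$.
\end{itemize}

\begin{lemma}\label{le:states}
For each $t$, the $t$-admissible pieces have $2^{O(k)}$ different $t$-signatures.
\end{lemma}
\begin{proof}
There are at most two choices for $|X|$, and at most $16g_c^2+1$ for each $n_c(J)$. By (A3) and Lemma~\ref{le:count} there are $2^{O(k)}$ choices for the rare jobs. If $F_c(\theta)\le2^t$, then all types $(c,i)$ with $i<\theta$ are rare, so $\psi_{c,\theta}(J)$ is already determined. By Lemma~\ref{le:check}(a), class $c$ has $O(\sqrt{g_c}\log(2g_c))$ other open checkpoints, and each takes at most $16g_c^3+1$ values. The logarithm of the number of signatures is therefore
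\[
O(k)+\sum_{c=1}^kO\big(\sqrt{g_c}\log^2(2g_c)\big)=O(k)+\sum_{c=1}^kO\big((k/c)^{3/4}\big)=O(k).\qedhere
\]
\end{proof}

We use the theorem of Beck and Fiala~\cite{BF} in its vector form: if real vectors $v_1,\dots,v_r$ have $\ell_1$-norm at most $1$, then $\|\sum_j\pm v_j\|_\infty\le2$ for some choice of signs.

\begin{lemma}\label{le:tree}
Suppose $|X|=m$ and $J(X)=b$. Then there is a complete binary tree of pieces, of depth $L$ and with root $X$, in which each inner node is the union of its two children and each node at depth $t$ is $t$-admissible.
\end{lemma}
\begin{proof}
The \emph{age} of a job is the least depth at which its type is rare. For a multiset $J$, let $W_a(J)$ be the weight of its jobs of age $a$, and $W_{\le a}(J)$ the weight of those of age at most $a$. We construct the tree from the top. A node at depth $t$ with jobs $J$ will satisfy (A1) and
\begin{equation}\label{eq:inv}
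c\,|J(c,i)-b(c,i)/2^t|\le8k,\qquad W_{\le t}(J)\le20k,\qquad W_a(J)\le2k\cdot2^{a-t}+8k
\end{equation}
for all types $(c,i)$ and all $a>t$. The first inequality bounds the deviation of each multiplicity by $8g_c$, and so implies (A2) and (A4). The second is (A3). The root satisfies all of these conditions.

Consider a node at depth $t<L$. With each of its configurations $C$ we associate the vector whose coordinates are $c\,C(c,i)$ for all types, $W_{\le t+1}(C)$, and $W_a(C)$ for all ages $a>t+1$. By \eqref{eq:profile} its $\ell_1$-norm is at most $2k$. Pair up the configurations, adding a placeholder with vector $0$ if their number is odd. The difference of the two vectors of a pair has $\ell_1$-norm at most $4k$. We apply the Beck--Fiala theorem to these differences, and let the signs decide which member of each pair goes to which child. The placeholder is then discarded.

The cardinalities of the children differ by at most one, so (A1) is preserved. In each coordinate, each child is within $4k$ of one half of the parent. This preserves the first and third inequalities of \eqref{eq:inv}. Finally, the parent has $W_{\le t+1}\le20k+12k$, so each child has $W_{\le t+1}\le16k+4k$.
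\end{proof}

\begin{lemma}\label{le:dp}
In $2^{O(k)}\log^{O(1)}n$ time we can either conclude that $b$ is not a sum of $m$ $T$-configurations, or find a piece $X$ such that $|X|=m$ and $J(X)$ is good.
\end{lemma}
\begin{proof}
We compute tables $\mathcal T_L,\dots,\mathcal T_0$. The candidates for $\mathcal T_L$ are all pieces with at most one configuration. For $t<L$, the candidates for $\mathcal T_t$ are the unions of two, possibly equal, members of $\mathcal T_{t+1}$. Among the $t$-admissible candidates we keep one for each $t$-signature. We output a member $X$ of $\mathcal T_0$ such that $J(X)$ agrees with $b$ in its profile and at all checkpoints that are open at depth $0$. If there is none, we reject. The running time follows from Lemmas~\ref{le:count} and~\ref{le:states}.

Suppose $b$ is a sum of $m$ $T$-configurations, and take the tree of Lemma~\ref{le:tree}. By induction from the leaves, the $t$-signature of each node at depth $t$ occurs in $\mathcal T_t$. For the root this shows that we do not reject.

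Now let $X$ be the output. By (A1), $|X|=m$. Consider a checkpoint $\theta$ of class $c$ that is not open at depth $0$, and let $t\in[1,L]$ be the least depth at which it is open. The piece $X$ is a union of $2^t$ members of $\mathcal T_t$. Adding up (A4) for these members gives
\[
\psi_{c,\theta}(J(X))\le\psi_{c,\theta}(b)+16g_c^32^{t-1}<\psi_{c,\theta}(b)+F_c(\theta).
\]
Thus $J(X)$ is good.
\end{proof}

\subsection{Construction of the Schedule}

For a multiset $P$ of $r$ numbers, let $\Pi(P)\subseteq\mathbb R^r$ be the convex hull of its orderings. Let $\phi_P(y)$ be the sum of its $y$ smallest members, and write $v(Y)=\sum_{s\in Y}v_s$. By Rado's theorem~\cite{Rado}, $\Pi(P)$ is described by
\begin{equation}\label{eq:rado}
v(Y)\ge\phi_P(|Y|)\qquad\text{for all }Y\subseteq\{1,\dots,r\},
\end{equation}
with equality for the full set. Any vector that satisfies the inequalities \eqref{eq:rado} dominates a point of $\Pi(P)$. Indeed, we can decrease its coordinates until each lies in a tight set, and a union of tight sets is tight because $\phi_P$ is convex.

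Suppose some machines are given profiles that add up to the profile of a multiset $J$. A machine with profile $(n_c)$ has $n_c$ \emph{slots} of class $c$. A \emph{fractional filling} gives each slot a value such that, for each $c$, the values of the slots of class $c$ form a point of $\Pi(P_c)$. Here $P_c$ is the multiset of sizes of class $c$ in $J$. The next lemma is a variant of the rounding result of~\cite{BRVW}. A short proof is given in Appendix~\ref{app:round}.

\begin{lemma}\label{le:round}
Let $T'=O(k^2)$ be an integer. If some fractional filling has total value at most $T'$ on each machine, then in $(k+|J|)^{O(1)}$ time we can assign the jobs of $J$ bijectively to slots of their classes so that each load is at most $T'+2k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:test}]
We apply Lemma~\ref{le:dp}. Suppose it returns $X$, and let $J=J(X)$. We give the machines the profiles of the configurations in $X$. Let $m_\rho$ be the number of machines with profile $\rho$.

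We first show that $b$ has a schedule with these profiles and makespan at most $T+5k$. If a slot $s$ is occupied in $X$ by a job of type $(c,i_s)$, we give it the value $c(k+i_s+3)$. By \eqref{eq:profile} each machine has total value at most $T+3k$. Let $Y$ be a set of $y\ge1$ slots of class $c$, and let $\theta$ be the $y$-th smallest offset of class $c$ in $b$. By Lemma~\ref{le:check}(b),
\[
\sum_{s\in Y}(i_s+3)\ge y\theta-\psi_{c,\theta-3}(J)\ge y\theta-\psi_{c,\theta}(b).
\]
The right side is the sum of the $y$ smallest offsets of class $c$ in $b$. So the values satisfy \eqref{eq:rado} in each class, and they dominate a fractional filling for $b$. By Lemma~\ref{le:round} the desired schedule exists.

We do not compute this schedule, as that would take too long. Instead we solve the following linear program, in which $C$ ranges over the $(T+5k)$-configurations:
\[
\sum_Cx_C\,C=b,\qquad\sum_{C\text{ has profile }\rho}x_C=m_\rho\quad\text{for all }\rho,\qquad x\ge0 .
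\]
We have just shown that it is feasible. It has $2^{O(k)}$ variables and constraints, so it can be solved in $2^{O(k)}\log^{O(1)}n$ time. We use each configuration $C$ on $\lfloor x_C\rfloor$ machines. With $x'_C=x_C-\lfloor x_C\rfloor$, the remaining jobs are $b'=\sum_Cx'_C\,C$, and there remain $m'_\rho=\sum_{C\text{ has profile }\rho}x'_C$ machines of profile $\rho$. In particular $|b'|=2^{O(k)}$.

On each remaining machine of profile $\rho$, we place each configuration $C$ of that profile into the slots to the extent $x'_C/m'_\rho$. The amount placed of each type is spread evenly over the jobs of $b'$ of that type. In each class this defines a doubly stochastic matrix between slots and jobs. By Birkhoff's theorem, the resulting average sizes form a fractional filling for $b'$. Each machine has total value at most $T+5k$. Lemma~\ref{le:round} now completes the schedule in $2^{O(k)}$ time, with makespan at most $T+7k$. All profiles come from $X$, so \eqref{eq:profile} holds.
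\end{proof}

\section{Lower Bounds for Approximation Schemes}\label{sec:lower}

\begin{theorem}\label{th:reduction}
Given a 3SAT instance of size $N$, in $2^{O(\sqrt N)}$ time we can construct an integer $K=O(N\log^*N)$ and a scheduling instance with $2^{O(\sqrt N)}$ jobs and integer processing times, such that $\OPT\le K$ if and only if the 3SAT instance is satisfiable.
\end{theorem}

This implies Theorem~\ref{th:sat}. If $\eps<1/K$, then $(1+\eps)K<K+1$. Since all loads are integers, a single call of the PTAS decides whether $\OPT\le K$. Theorem~\ref{th:subset} is proved with the same tools at the end of the section.

\subsection{Overview of the Reduction}

The first step shows that a scheduling instance can simulate a sparse system of integer inequalities laid out on a grid. The makespan is proportional to the area of the grid. The coefficients have to be small, but the right-hand sides and the values of the variables affect only the number of jobs. In effect, an addition of long integers costs $O(1)$ units of makespan.

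With long integers, many Boolean constraints can be merged into one equation $\sum_js_ja_j=t$ in signs $s_j\in\{-1,1\}$. The difficulty is to form the products $s_ja_j$. Forming one product by repeated doubling costs $\log|a_j|$ steps, and this cancels the gain.

We therefore treat $w$ signs together. They are encoded by one odd integer $u$ with $|u|<2^w$. The point $(u,u^2)$ is an extreme point of the region above the parabola. We show that for this reason $O(w)$ linear inequalities can recover all $w$ signs from a magnified copy of the point, each at the magnified scale. It remains to certify that a guessed number equals $u^2$. Modulo squares of small primes, this task reduces to the same task for numbers of $O(\log w)$ bits, whose total length is only $(1+o(1))w$. The recursion has $O(\log^*w)$ levels, and each level costs $O(w)$.

\subsection{Construction of the Scheduling Instance}

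A \emph{local system of degree $D$} on the $a\times\ell$ grid is a system of linear inequalities with integer data. Its variables and its inequalities are called \emph{objects}. Each object $\kappa$ has a position $\pi(\kappa)=(\pi_1(\kappa),\pi_2(\kappa))$ in $\{0,\dots,a-1\}\times\{0,\dots,\ell-1\}$, and we require the following.
\begin{itemize}
\item At most $D$ objects share a position.
\item If the variable $x$ occurs in the inequality $e$, then $\pi(e)-\pi(x)\in\{0,1\}^2$.
\item For each variable, the absolute values of its coefficients add up to at most $D-1$.
\end{itemize}
The right-hand sides are arbitrary integers. An equation stands for two inequalities.

\begin{lemma}\label{le:local}
Fix $D$. Given a local system of degree $D$ on the $a\times\ell$ grid and an integer $U\ge1$, we can construct an integer $K=O(a\ell)$ and a scheduling instance with $O(a\ell U)$ jobs and integer processing times, such that $\OPT\le K$ if and only if the system has an integer solution with all values in $[-U,U]$. The construction takes time polynomial in $a\ell U$ and the length of the system.
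\end{lemma}

Put $V=2U$ and shift the variables to the range $[0,V]$. The \emph{literals} of a variable $x$ are $x$ and $\bar x=V-x$. Each inequality $e$ can be rewritten to say that a sum of $d_e$ literals, with repetitions allowed, is at most an integer $\beta_e$. If some $\beta_e$ is negative, we output a trivial instance with $\OPT>K$. Otherwise we may assume $0\le\beta_e\le d_eV$.

The \emph{pattern} $P_\lambda$ of a literal $\lambda$ of $x$ is a multiset of objects. It contains $x$ once, and each inequality $e$ as often as $\lambda$ occurs in $e$. Thus $|P_\lambda|\le D$.

Number the objects at each position. The \emph{color} $\chi(\kappa)\in\{0,\dots,4D-1\}$ encodes the number of $\kappa$ together with $\pi(\kappa)\bmod2$. We set
\[
\Gamma=(D+1)^{4D},\qquad H=D^2\Gamma a\ell,\qquad T=3(D+1)H,\qquad K=(D+1)T+D,
\]
\[
\sigma(\kappa)=H+\Gamma\big(D\ell\,\pi_1(\kappa)+\pi_2(\kappa)\big)+(D+1)^{\chi(\kappa)} .
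\]
Then $H\le\sigma(\kappa)<H+H/D$. Hence the sum $\sigma(P_\lambda)$ over a pattern is less than $(|P_\lambda|+1)H\le T/3$.

Each job has a \emph{base} and a \emph{surcharge}. Its processing time is $D+1$ times its base, plus its surcharge. As in~\cite{CJZ}, huge jobs are used to create gaps.
\begin{itemize}
\item Huge jobs: for each literal $\lambda$ there are $V$ jobs with base $T-\sigma(P_\lambda)$ and surcharge $0$.
\item Variable jobs: for each variable $x$ there are $2V$ jobs with base $\sigma(x)$. Of these, $V$ are \emph{marked} and have surcharge $D$. The others have surcharge $0$.
\item Inequality jobs: for each inequality $e$ there are $d_eV$ jobs with base $\sigma(e)$. Of these, $\beta_e$ have surcharge $0$. The others have surcharge $1$.
\end{itemize}
There is one machine for each huge job. Each object has exactly as many jobs as are needed to realize every pattern $V$ times. Consequently the average base load of a machine is $T$.

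\paragraph{From the Local System to Scheduling.}
Given a solution, we use $V$ machines for each literal $\lambda$. Each of them receives a huge job of $\lambda$ and further jobs according to $P_\lambda$. The number of these machines that receive a marked job is the value of $\lambda$. Since $x+\bar x=V$, this uses up the marked jobs. Since every inequality holds, there are enough inequality jobs of surcharge $0$ for all machines with a marked job. The other inequality jobs fill the remaining places. Each machine has base load $T$ and total surcharge at most $D$, so its load is at most $K$.

\paragraph{From Scheduling to the Local System.}
Consider a schedule of makespan at most $K$. No base load exceeds $T$. So every base load equals $T$, and every total surcharge is at most $D$. Huge jobs have base above $T/2$, so each machine has exactly one of them.

Consider a machine whose huge job belongs to a literal $\lambda$ of $x$. The bases of its other jobs add up to $\sigma(P_\lambda)<(|P_\lambda|+1)H$. Hence there are at most $|P_\lambda|\le D$ such jobs. Reducing modulo $\Gamma$ and reading the digits in base $D+1$, we see that their multiset of colors is that of $P_\lambda$. A sum of at most $D$ values of $\pi_2$ is less than $D\ell$, so their positions also have the same vector sum as those of $P_\lambda$.

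Match the jobs to the members of $P_\lambda$ by color. A member at position $z_j$ is matched to a job whose object has position $z_j+2u_j$, where $u_j\in\mathbb Z^2$ and $\sum_ju_j=0$. We now use the strict convexity of the squared norm, as in Behrend's construction~\cite{Behrend}. For $z=\pi(x)+(\frac12,\frac12)$ we have $\|z_j-z\|_\infty=\frac12$. Also $\|u_j\|_1\le\|u_j\|_2^2$, and therefore
\[
\sum_j\big(\|z_j+2u_j\|_2^2-\|z_j\|_2^2\big)=4\sum_j\|u_j\|_2^2+4\sum_j\langle z_j-z,u_j\rangle\ge2\sum_j\|u_j\|_2^2 .
\]
Summed over all machines, the left side is zero, because each object has as many jobs as it has places in the patterns. Thus every $u_j$ is zero. Position and color determine an object, so every machine follows its pattern.

Let the value of $\lambda$ be the number of its machines that hold a marked job. Then $x+\bar x=V$ for each variable $x$. On a machine with a marked job, all inequality jobs have surcharge $0$. Only $\beta_e$ such jobs exist for $e$, so $e$ is satisfied. This proves Lemma~\ref{le:local}.\qed

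\subsection{Signs and Squares}

We describe local systems by programs. An \emph{additive program} is a straight-line program on integer registers, which are initially zero. Its instructions are
\[
\text{guess }R,\qquad R\leftarrow\Lambda,\qquad\text{assert }\Lambda\ge0 .
\]
A guess gives the register $R$ an arbitrary integer value. The expression $\Lambda$ is a linear form in the registers with coefficients in $\{-4,\dots,4\}$, plus an \emph{arbitrary} integer constant. A run is \emph{accepting} if all assertions hold. Its \emph{magnitude} is the largest absolute value that a register takes. Loops and calls below are always unrolled, and a subroutine receives its input in designated registers.

A program with $r$ registers and $\ell-1$ instructions is a local system of degree $O(r)$ on the $1\times\ell$ grid. At position $(0,t)$ we place the contents of the registers after step $t$, and the $O(r)$ inequalities that describe this step. The integer solutions are the accepting runs.

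A register can be multiplied by a known integer $c\ge2$ with $O(\log c)$ doublings and additions. By guessing the quotient, we can assert divisibility by $c$ at the same cost.

\paragraph{Recovering Signs from a Square.}
The following program is based on the sawtooth description of the parabola, which is known from approximation theory~\cite{Yarotsky} and mixed integer programming~\cite{BHH}. Let $w,M$ be positive integers and $E=4^wM$. On input $(u,y)$, the program $\Fold(w,M)$ proceeds as follows.
\begin{enumerate}
\item Set $A\leftarrow2^wMu$ and $B\leftarrow My$.
\item In round $j=0,\dots,w-1$:
\begin{enumerate}
\item guess $G$, and assert $G\ge A$ and $G\ge-A$;
\item set $A\leftarrow2G-E$ and $B\leftarrow4B-4G+E$.
\end{enumerate}
\item Assert $A=B=0$.
\end{enumerate}
Its length is $O(w+\log M)$. Between (a) and (b) we may insert instructions that leave $A,B,G$ unchanged. In particular we may insert \emph{sign gates}. A sign gate takes a value $Z$, guesses an output $Z'$, and asserts with four instructions that
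\[
|Z'-Z|\le G-A\qquad\text{and}\qquad|Z'+Z|\le G+A .
\]
Signs are encoded by the formula
\begin{equation}\label{eq:signs}
u=\sum_{j=0}^{w-1}2^{w-1-j}\,s_0s_1\cdots s_j ,
\end{equation}
which is a bijection between the vectors $s\in\{-1,1\}^w$ and the odd integers $u$ with $|u|<2^w$.

\begin{lemma}\label{le:fold}
\emph{(a)} For every accepting run of $\Fold(w,M)$ with $y=u^2$, there are signs $s_j$ satisfying \eqref{eq:signs} such that every sign gate of round $j$ outputs $s_jZ$.

\emph{(b)} Let $s\in\{-1,1\}^w$, let $u$ be given by \eqref{eq:signs}, and let $y=u^2$. Then $\Fold(w,M)$ has an accepting run with $|A|,|B|,|G|\le E$, in which a sign gate of round $j$ can output $s_jZ$ whenever $|Z|\le M$.
\end{lemma}
\begin{proof}
Let $A_j,B_j$ be the values after $j$ rounds, and let $G_j$ be the guess of round $j$. Put $\Delta_j=EB_j-A_j^2$. If $y=u^2$, then $\Delta_0=0$. Moreover
\[
\Delta_{j+1}=4(EB_j-G_j^2)=4\Delta_j-4(G_j^2-A_j^2).
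\]

(a) We have $G_j\ge|A_j|$ for all $j$, and $\Delta_w=0$. This forces $G_j=|A_j|$ for all $j$. Choose $s_j$ with $A_j=s_jG_j$. One of the two constraints of a sign gate then reads $|Z'-s_jZ|\le0$. Also
\begin{equation}\label{eq:back}
A_w=0,\qquad A_j=s_j(A_{j+1}+E)/2 .
\end{equation}
Unrolling this recurrence and using $A_0=Eu/2^w$ gives \eqref{eq:signs}.

(b) Define $A_j$ by \eqref{eq:back}. By downward induction, for $j<w$ the number $A_j$ is an odd multiple of $E/2^{w-j}$, has sign $s_j$, and satisfies $|A_j|<E$. In particular $|A_j|\ge M$. By \eqref{eq:signs}, $A_0=2^wMu$. The guesses $G_j=|A_j|$ produce exactly this sequence and keep $\Delta_j=0$. Hence $B_j=A_j^2/E\in[0,E]$ and $B_w=0$. For $Z'=s_jZ$, the constraints of a sign gate become $0\le0$ and $2|Z|\le2|A_j|$.
\end{proof}

Sign gates allow us to multiply by $u$. Start with a value $Z$ and with $Q=0$. In each round, replace $Z$ by the output of a sign gate, and set $Q\leftarrow2Q+Z$. If $y=u^2$, then by \eqref{eq:signs} the final value of $Q$ is $u$ times the initial value of $Z$. This costs $O(w)$ further instructions.

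\paragraph{Verifying a Square.}
Chinese remaindering is a classical way to define products by means of addition~\cite{FR}, and Horie and Watanabe~\cite{HW} apply it recursively to verify products by circuits. We work modulo squares of primes. This keeps the total length of the numbers from doubling at each level of the recursion.

\begin{lemma}\label{le:square}
For each $w\ge1$ we can construct in $w^{O(1)}$ time a program $\Sq(w)$ with $O(1)$ registers and $O(w\log^*w)$ instructions, which has an accepting run on input $(u,y)$ if and only if $|u|<2^w$ and $y=u^2$. In that case it has an accepting run of magnitude $2^{O(w)}$.
\end{lemma}
\begin{proof}
A pair $(u,y)$ has \emph{width $w$} if $|u|<2^w$ and $0\le y<4^w$. One register $S$ serves as a stack of pairs. To push a pair of width $w$, we assert the bounds on $u$ and $y$ and set
\[
S\leftarrow2^{3w+1}S+4^w(u+2^w)+y .
\]
To pop it, we guess $u$, $y$ and the former value of $S$, and assert the bounds and this equation. These assertions determine the guesses uniquely. Both operations cost $O(w)$ instructions.

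We define a program $\Verify(w)$ with the following property. If the top of the stack is a pair $(u,y)$ pushed with width $w$, then it has an accepting run if and only if $y=u^2$. Every accepting run removes this pair and leaves the rest of the stack unchanged. The program $\Sq(w)$ pushes its input on the empty stack and calls $\Verify(w)$.

$\Verify(w)$ first pops $(u,y)$. Let $w_0$ be a sufficiently large constant. If $w\le w_0$, it guesses $e_i\in\{0,1\}$ for each $i$ with $|i|<2^w$ in turn, and checks that $\sum e_i=1$, $\sum ie_i=u$ and $\sum i^2e_i=y$.

Now let $w>w_0$. Let $\mathcal P$ be the shortest initial segment of the odd primes whose product is at least $2^w$, and put $w_p=\lceil\log p\rceil$. By Chebyshev's estimates, the primes in $\mathcal P$ are $O(w)$ and their number is $O(w/\log w)$. Thus, for an absolute constant $C$,
\begin{equation}\label{eq:primes}
w_p\le2\log w\le\sqrt w,\qquad\sum_{p\in\mathcal P}w_p\le(1+C/\log w)\,w .
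\end{equation}
For each $p\in\mathcal P$ the program performs three steps, which take $O(w_p)$ instructions.
\begin{enumerate}
\item Guess a pair $(v,z)$ and push it with width $w_p$.
\item Guess $Z$. Assert that $p$ divides $u-v$ and that $p^2$ divides $2u-v-Z$.
\item Run $\Fold(w_p,p^2)$ on $(v,z)$, and use it to multiply $Z$ as described above. Assert that $p^2$ divides $y-Q$, where $Q$ is the result.
\end{enumerate}
Afterwards it calls $\Verify(w_p)$ for all $p\in\mathcal P$ in reverse order. At that point only the stack has to be preserved, so all calls can share the same $O(1)$ registers.

Consider an accepting run. By induction $z=v^2$ for every $p$. By Lemma~\ref{le:fold}(a), $Q=vZ$, where $Z$ is the value guessed in step 2. Hence
\[
y\equiv v(2u-v)=u^2-(u-v)^2\equiv u^2\pmod{p^2}.
\]
Both $y$ and $u^2$ lie in $[0,4^w)$, and $\prod_pp^2\ge4^w$. So $y=u^2$.

Conversely, let $y=u^2$. The $2^{w_p}\ge p$ odd integers of absolute value below $2^{w_p}$ cover all residues modulo $p$. Choose such a $v$ with $v\equiv u\pmod p$, let $z=v^2$, and let $Z\in[0,p^2)$ be congruent to $2u-v$ modulo $p^2$. By Lemma~\ref{le:fold}(b) and induction, these choices extend to an accepting run. The call itself uses values of $O(w)$ bits and pushes $O(w)$ bits. By \eqref{eq:primes}, the widths along a chain of nested calls add up to $O(w)$. So the run of $\Sq(w)$ has magnitude $2^{O(w)}$.

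Finally, let $\tau(w)\,w$ be the length of $\Verify(w)$. For $w>w_0$, \eqref{eq:primes} gives
\[
\tau(w)\le O(1)+(1+C/\log w)\max_{p\in\mathcal P}\tau(w_p).
\]
Follow the maximizing widths until a width of at most $w_0$ is reached. This takes $O(\log^*w)$ steps, since $w_p\le2\log w$. The logarithm of the width at least halves in each step, so the product of the factors $1+C/\log w$ along the way is $O(1)$. Therefore $\tau(w)=O(\log^*w)$.
\end{proof}

By a \emph{sign generator} for $(w,M)$ we mean the program that guesses $(u,y)$, runs $\Sq(w)$ on a copy of this pair, and then runs $\Fold(w,M)$ on it. Lemmas~\ref{le:fold} and~\ref{le:square} give the following.

\medskip
\noindent{\bf Observation.} Let $M=2^{O(w)}$. A sign generator has $O(1)$ registers and length $O(w\log^*w)$. In every accepting run, the sign gates of round $j$ all multiply by the same sign $s_j$. Every vector $s\in\{-1,1\}^w$ arises in an accepting run of magnitude $2^{O(w)}$, provided that the inputs of the gates have absolute value at most $M$.

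\subsection{From 3SAT to Scheduling}

The following normal form is proved in Appendix~\ref{app:array}.

\begin{lemma}\label{le:array}
Given a 3SAT instance of size $N$, in polynomial time we can construct a $q\times q$ array with $q=O(\sqrt N)$ and five unknown signs in each cell, together with one linear equation on the signs of each row and one on the signs of each column. All coefficients and right-hand sides are integers of absolute value $2^{O(q)}$. The equations have a common solution if and only if the instance is satisfiable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:reduction}]
Index the rows and columns of the array by $0,\dots,q-1$, and let $M=2^{O(q)}$ bound the coefficients. For row $i$ we take a sign generator for $(5q,M)$. Its rounds correspond to the signs of the row, cell by cell. In each round we load two constants, namely the coefficients of the current sign in its row equation and in its column equation, and pass each through a sign gate.

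The outputs of the first kind are added up in a register $R$. At the end we assert that $R$ equals the right-hand side of the row equation. The outputs of the second kind are added up in a register $R'$, which is reset at the start of each cell.

The $q$ programs differ only in their constants. So there is a time $t_j$, independent of $i$, at which $R'$ holds the contribution $R'_{ij}$ of cell $(i,j)$ to its column equation. We place the program of row $i$ in row $i$ of a $q\times\ell$ grid, where $\ell=O(q\log^*q)$. At position $(i,t_j)$ we add a variable $\xi_{ij}$ and the equation $\xi_{ij}=\xi_{i-1,j}+R'_{ij}$, where $\xi_{-1,j}$ stands for $0$. At position $(q-1,t_j)$ we also require that $\xi_{q-1,j}$ equals the right-hand side of column $j$.

This is a local system of constant degree. By the Observation, each of its integer solutions yields a solution of the array. Conversely, each solution of the array yields an integer solution with absolute values at most $U=2^{O(q)}$. Lemma~\ref{le:local} gives a scheduling instance with $K=O(q\ell)=O(N\log^*N)$ and $2^{O(\sqrt N)}$ jobs.
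\end{proof}

\subsection{From Subset Sum to Scheduling}

\begin{proof}[Proof of Theorem~\ref{th:subset}]
Let the numbers be $0\le a_1,\dots,a_N<2^N$ and let the target be $t_0$. We have to decide whether $\sum_is_ia_i=t$ for some signs $s_i$, where $t=2t_0-\sum_ia_i$. We may assume $|t|\le\sum_ia_i$.

Fix a constant $q$, and let $w=\lceil N/q\rceil$ and $M=2^w$. Write $a_i=\sum_{h=0}^{q-1}a_{ih}M^h$ and $t=\sum_{h=0}^{q-1}t'_hM^h$, where $0\le a_{ih}<M$ and $|t'_h|\le NM$. We run $q$ sign generators for $(w,M)$ one after another, and use the first $N$ signs. With $q$ sign gates per round and $q$ additional registers, we compute
\[
R_h=\sum_is_ia_{ih}-t'_h\qquad(0\le h<q).
\]
The equation $\sum_hR_hM^h=0$ holds if and only if there are integer carries $\gamma_h$ with $\gamma_0=\gamma_q=0$ and $R_h+\gamma_h=M\gamma_{h+1}$. We guess the carries and assert these equations with $O(qw)$ instructions. Since $|R_h|\le2NM$, the carries have absolute value at most $4N$.

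For fixed $q$, this program has $O(1)$ registers and length $O(N\log^*N)$. It has an accepting run if and only if the Subset Sum instance is solvable. In that case it has one of magnitude $N2^{O(w)}$, where the constant in the exponent does not depend on $q$.

Lemma~\ref{le:local} gives a scheduling instance with $K=O(N\log^*N)$. We call the PTAS with $K<1/\eps=\Theta(N\log^*N)$, so that $(1/\eps)/\log^*(1/\eps)=O(N)$. The total time is $2^{o(N)+O(N/q)}$, and the constant in $O(N/q)$ does not depend on $q$. For a large enough $q$ this is $O(2^{\delta N})$.
\end{proof}

\appendix

\section{From Fractional Fillings to Schedules}\label{app:round}

\begin{proof}[Proof of Lemma~\ref{le:round}]
We maintain a partition of the slots and jobs into \emph{groups}. Each group consists of equally many slots and jobs, all of one class. Initially the groups are the nonempty classes. A slot is \emph{free} if its group has at least two slots. A machine is \emph{active} if it has at least three free slots.

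Let $Q$ be the polytope of all vectors $v$ of slot values that satisfy two conditions. On each group, $v$ lies in $\Pi(P)$, where $P$ is the multiset of sizes in the group. On each active machine, the total value is at most $T'$. We maintain a current point of $Q$. At the start it is the assumed fractional filling, which the algorithm need not know.

Suppose there are $r>0$ free slots. We compute a vertex $v$ of $Q$ and make it the current point. This takes polynomial time, because \eqref{eq:rado} can be separated by sorting~\cite{GLS}. The equations that fix the totals of the groups define an affine space of dimension at least $r/2$, while at most $r/3$ machines are active. Hence \eqref{eq:rado} is tight at $v$ for some nonempty proper subset $Y$ of the slots of a group. Such a set can be found by sorting.

We split this group into two. One part consists of $Y$ and the $|Y|$ smallest jobs, and the other part is the rest. The subsets of $Y$ satisfy \eqref{eq:rado} for the first part. For a set $Y'$ of slots in the second part we have
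\[
v(Y')=v(Y\cup Y')-v(Y)\ge\phi_P(|Y|+|Y'|)-\phi_P(|Y|),
\]
which is \eqref{eq:rado} for that part. Both totals are exact, and no machine becomes active. So $v$ lies in the new polytope $Q$.

After at most $|J|$ splits, each group consists of one slot and one job, and this is our assignment. Consider a machine at the first moment at which it is not active. Its total value under the current point is at most $T'$. Each of its slots that is not free already has the size of its final job as its value. It has at most two free slots, and the value of each differs by less than $k$ from every size of its class. So its final load is at most $T'+2k$.
\end{proof}

\section{From 3SAT to an Array of Signs}\label{app:array}

The proof uses a greedy grouping, in the spirit of the reductions for a fixed number of machines in~\cite{CJZ,BDW}.

\begin{proof}[Proof of Lemma~\ref{le:array}]
By Tovey's transformation~\cite{Tovey}, we may assume that each clause has one, two or three literals, that each variable occurs at most three times, and that there are $N'=O(N)$ variables. Let $r=\lceil\sqrt{N'}\rceil$ and $q=9r+1$.

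Distribute the variables over the rows, at most $r$ per row. A clause \emph{meets} the rows of its variables. Each row is met by at most $3r$ clauses, so each clause shares a row with at most $9r$ others. We can therefore assign the clauses greedily to the $q$ columns so that no two clauses of one column meet a common row.

For each occurrence of a variable in a clause, we put a sign into the cell given by the row of the variable and the column of the clause. The value $1$ means that the variable is true. A clause with $h$ literals also gets $h-1$ slack signs, which we put into the cell of its first literal. Each cell serves at most one clause, so it has at most five signs. We pad it to five.

In each row we write equations $s-s'=0$ which say that the occurrences of each variable agree. For each clause we write the equation
\[
l_1+\dots+l_h+e_1+\dots+e_{h-1}=1 .
\]
Here $l_j$ is the sign of the $j$-th occurrence, negated if the literal is negative, and the $e_j$ are the slack signs. The slack signs can be chosen to satisfy this equation if and only if some $l_j$ equals $1$. So the system is solvable if and only if the formula is satisfiable.

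Each row and each column has at most $q$ equations. For any choice of signs, the two sides of an equation differ by at most $6$. We multiply the equations of a row or column by $1,8,8^2,\dots$ and add them. Reducing repeatedly modulo $8$ shows that the sum holds if and only if all its constituents hold. The resulting numbers have absolute value $2^{O(q)}$.
\end{proof}

\end{document}
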